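\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\overline\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\rmax}{\widetilde{\max}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\title{Uniform equivalence of K\"ahler-Ricci flows on Fano manifolds}
\author{Claude}
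\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two normalized K\"ahler-Ricci flows on a Fano manifold remain uniformly equivalent for all time. No stability or curvature condition is assumed. As a consequence, the curvature scales of the two flows are comparable at every point, and all of their blow-up limits are biholomorphic.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we study how the normalized K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\partial\omega_t}{\partial t}=-\Ric(\omega_t)+\omega_t,\qquad \omega_0\in2\pi c_1(M),
\end{equation}
on a Fano manifold $M$ depends on its initial metric. Our main result is

\begin{theo}\label{th1}
Let $\omega_t$ and $\omega_t'$ be two solutions of \eqref{krf} on a Fano manifold $M$. Then there is a constant $C$ such that
\[
e^{-C\delta}\omega_t\le\omega_t'\le e^{C\delta}\omega_t\quad\text{on }M\times[0,\infty),\qquad
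\delta=\sup_M|\omega_0'-\omega_0|_{\omega_0}.
\]
Moreover, $C$ is uniform when $\omega_0$ and $\omega_0'$ vary in a $C^\infty$-compact set of K\"ahler metrics.
\end{theo}

When $M$ is K\"ahler-Einstein, convergence of the flow from every initial metric was announced by Perelman and proved by Tian and Zhu [TZ2]. In [TZ3] they showed that if one flow converges smoothly to a K\"ahler-Einstein metric, possibly for another complex structure, then every flow does (see also [SW]). In general the flow converges to a possibly singular K\"ahler-Ricci soliton [TZh], [CW], [Ba], [CSW], and the curvature can be unbounded [LTZ]. Neither the limit of the entropy [DSz] nor the limit space [HL], [WZ] depends on the initial metric. Finer asymptotics are studied in [As] when the limit is a smooth K\"ahler-Einstein manifold.

These results do not compare two flows in the regions where the curvature blows up. Theorem \ref{th1} does, and at every scale. Let $r(x,t)$ be the largest $r\le1$ such that $|\Rm(\omega_t)|\le r^{-2}$ on $B_{\omega_t}(x,r)$, and define $r'(x,t)$ in the same way for $\omega_t'$.

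\begin{theo}\label{th2}
In the situation of Theorem \ref{th1}, we have $C^{-1}r\le r'\le Cr$ on $M\times[0,\infty)$. In particular, the ratio of $1+\sup_M|\Rm(\omega_t)|$ and $1+\sup_M|\Rm(\omega'_t)|$ is bounded above and below. For any $x_i\in M$, $t_i\to\infty$ and $\lambda_i\ge1$, along a subsequence, the identity maps
\[
(M,\lambda_i\omega_{t_i},x_i)\to(M,\lambda_i\omega'_{t_i},x_i)
\]
converge to a bi-Lipschitz biholomorphism between the pointed Gromov-Hausdorff limits.
\end{theo}

For flows with nef canonical bundle, the singularity type is known to be independent of the initial metric [Zy], [WoZ]. There one applies the maximum principle with a reference flow of bounded curvature. Such a flow need not exist on a Fano manifold.

As in [TZ3], we join the two initial metrics by a path and use that the limit of the entropy is constant along it. We then estimate the linearized flow. The difficulty is a borderline one. On a soliton, or on a Ricci-flat K\"ahler cone, the potentials of holomorphic Killing fields neither grow nor decay (cf. [HS], [CS]). On a nearby space they may therefore grow slowly. We show that their growth rate is governed by a single function $P$, and that $P$ is summable over all times and all scales. This rests on inequalities of {\L}ojasiewicz type. Since the limits are singular, the method used in [SW] and [CM] does not apply. We use instead an approximate Duistermaat-Heckman formula, the minimization principles of [TZ1] and [MSY], and Berndtsson's convexity theorem in the manner of [BL]. One step of the proof is that the Ricci curvature of \eqref{krf} is bounded. We do not treat the analogous question for other K\"ahler classes.

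The paper is organized as follows. In Section 2, we reduce Theorem \ref{th1} to two linear estimates, Propositions \ref{osc} and \ref{hess}. Section 3 contains the integration formula. Proposition \ref{osc} is proved in Section 4. In Sections 5 and 6, we study almost conical regions, and Proposition \ref{hess} is proved in Section 7. The two theorems are proved in Section 8.

\section{An approach by linearization}

Taking a product with $\mathbb{CP}^1$, we may assume $n=\dim M\ge2$. For a real function $f$ we write
\[
\Delta f=g^{j\bar k}f_{j\bar k},\quad |\nabla f|^2=g^{j\bar k}f_jf_{\bar k},\quad
Df=(\nabla_j\nabla_kf),\quad \nabla^{1,0}f=g^{j\bar k}f_{\bar k}\partial_j .
\]
If $Z=\nabla^{1,0}f$, then the real vector field $\sqrt{-1}(Z-\bar Z)$ preserves $f$ and $\omega$. Distances are normalized so that $\ddb|z|^2$ is the Euclidean metric. The notations $a\ls b$ and $O(b)$ refer to uniform constants. In an argument along a sequence, these may depend on the sequence but not on its index. Small constants $c>0$ and large constants $C,K$ may change from line to line.

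Fix a $C^\infty$-compact set $\cK$ of initial metrics. Passing to its closed convex hull, we may assume that it is convex. Along a flow, define the Ricci potential $u$ by
\[
\Ric(\omega_t)+\ddb u=\omega_t,\qquad d\nu=V^{-1}e^{-u}\omega_t^n,\qquad \int_Md\nu=1,
\]
where $V=\int_M\omega_t^n$. We give $-K_M$ the metric $e^{-u}\det g$, whose curvature is $\omega_t$. The following facts are known.

\begin{lem}\label{known}
For flows starting in $\cK$, we have:

(a) {\rm([ST], [Zq])} $|u|+|\nabla u|+|\Delta u|\ls1$. The Sobolev constants are bounded, and $\vol B(x,r)\gtrsim r^{2n}$ for $r\le1$.

(b) {\rm([CW], [CSW])} There is $m$ such that, for $t\ge1$, every $L^2$-orthonormal basis $\{s_a\}$ of $H^0(M,-mK_M)$ satisfies $\sum|s_a|^2\gtrsim1$ and $|s_a|+|\nabla s_a|\ls1$. Any sequence of time slices with $t_i\to\infty$ subconverges to a $\mathbb Q$-Fano variety $M_\infty$, smoothly on its regular part. After $m$ is replaced by a multiple, the bases converge to a basis of $H^0(M_\infty,-mK_{M_\infty})$ which generates the section ring of $-mK_{M_\infty}$.

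(c) {\rm([DSz])} $A(t)=\int_Mu\,d\nu$ increases to a limit $A_\infty$ which is independent of $\omega_0$.
\end{lem}

Write $\omega_0'=\omega_0+\ddb\phi$, and let $\omega^s_t=\omega_0+\ddb\phi^s_t$ be the flow starting at $\omega_0+s\ddb\phi$. We may take
\[
\partial_t\phi^s_t=\log\frac{(\omega^s_t)^n}{\omega_0^n}+\phi^s_t+u_{\omega_0},\qquad \phi^s_0=s\phi .
\]
Then $v=\partial_s\phi^s_t$ satisfies
\begin{equation}\label{lin}
\partial_tv=\Delta v+v,\qquad v(0)=\phi,\qquad \partial_s\omega^s_t=\ddb v .
\end{equation}
So Theorem \ref{th1} follows from a uniform bound for $|\ddb v|$. We obtain it from the next two propositions.

\begin{prop}\label{osc}
Along any flow starting in $\cK$, every solution of $\partial_tv=\Delta v+v$ satisfies $\osc v(t)\ls\osc v(0)$ for all $t\ge0$.
\end{prop}

\begin{prop}\label{hess}
Let $(M,\omega)$ be a compact K\"ahler manifold with $\omega\in2\pi c_1(L)$ for a line bundle $L$. Suppose that $|\Ric|\le1$ and that all unit balls have volume at least $\kappa>0$. Suppose also that $-mK_M$ has a holomorphic section $\sigma$ on $B(x_0,1)$ with $|\sigma|(x_0)=1$ and $|\nabla\sigma|\le1$, with respect to $\omega$. Then every smooth function $v$ satisfies
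\[
|\ddb v|(x_0)\le C(n,\kappa,m)\sup_{B(x_0,1)}\big(|v|+|\Delta v|+|\nabla\Delta v|\big).
\]
\end{prop}

\section{An approximate Duistermaat-Heckman formula}

In this section, we compute certain integrals up to an error which is linear in the failure of a symmetry. The first lemma is the usual proof of the invariance of equivariant integrals, with the errors kept.

\begin{lem}\label{trans}
Let $\mu^0,\mu^1,f$ be real functions on a K\"ahler manifold. Put $Z=\nabla^{1,0}\mu^0$, $\omega^\tau=\omega+\tau\ddb f$ and $\mu^\tau=(1-\tau)\mu^0+\tau\mu^1$. Let $\rho$ be a smooth function such that all $\rho(\mu^\tau)$, $0\le\tau\le1$, are supported in one compact set. Suppose that on this set $|\mu^0|+|\mu^1|+|\nabla f|+|\omega^1|\ls1$ and
\[
\|Zf-(\mu^1-\mu^0)\|_{L^1}+\|\iota_{\bar Z}\omega^1+\sqrt{-1}\partial\mu^1\|_{L^1}\ls\ep .
\]
Then $\int\rho(\mu^1)(\omega^1)^n=\int\rho(\mu^0)\omega^n+O(\ep)$.
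\end{lem}

\begin{proof}
After an integration by parts, the derivative of $\int\rho(\mu^\tau)(\omega^\tau)^n$ is
\[
\int\rho'(\mu^\tau)\big[(\mu^1-\mu^0)(\omega^\tau)^n-n\sqrt{-1}\partial\mu^\tau\wedge\db f\wedge(\omega^\tau)^{n-1}\big].
\]
Up to $O(\ep)$ we may replace $\sqrt{-1}\partial\mu^\tau$ by $-\iota_{\bar Z}\omega^\tau$. Since $\iota_{\bar Z}(\db f\wedge(\omega^\tau)^n)=0$, the bracket then becomes $(\mu^1-\mu^0-\bar Zf)(\omega^\tau)^n$.
\end{proof}

Next we choose a model for which the integral is topological. Let $\rmax$ be a regularized maximum. It is smooth, convex and nondecreasing, and it commutes with adding a constant to all arguments. It differs from $\max$ by at most $1$ and does not depend on arguments less than $\max-2$. For $w\in\mathbb R^N$ put $Z_w=\sum w_az_a\partial_a$. If all $w_a>0$, and $\alpha\in\mathbb R^N$, set
\[
U_w=\rmax_a\frac{\log|z_a|^2+\alpha_a}{w_a}.
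\]
This function is smooth and plurisubharmonic on $\mathbb C^N\setminus0$, and $Z_wU_w=1$. The following is a standard observation from tropical geometry.

\begin{lem}\label{trop}
Let $\cC\subset\mathbb C^N$ be a $d$-dimensional variety invariant under $Z_{w^*}$, where all $w^*_a>0$. Then $\alpha$ can be chosen so that, near each point of $\cC\setminus0$ and for $w$ near $w^*$, the function $U_w$ depends on at most $d$ coordinates. Any multiple of $w^*$ may be added to $\alpha$.
\end{lem}

\begin{proof}
For each set of $d+1$ coordinates, fix a nonzero $w^*$-homogeneous relation $\sum c_kz^k=0$ among them on $\cC$. Suppose that at some point the corresponding arguments of $U_{w^*}$ are all within $3$ of the maximum $y$. Then
\[
\log|z^k|^2=\langle w^*,k\rangle y-\langle\alpha,k\rangle+O(1),
\]
where $O(1)$ is independent of $\alpha$. If $\alpha$ is a large multiple of a generic vector, one term of the relation dominates the others. This is impossible.
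\end{proof}

We use this in two situations.

First, let $M_\infty\subset\mathbb{CP}^{N-1}$ have dimension $n$. Apply Lemma \ref{trop} to its affine cone with weights $(m,\dots,m)$, and call the resulting function $U$. Then $\omega_U=\ddb U$ and $\mu_w=Z_wU$ descend to projective space, and $\iota_{\bar Z_w}\omega_U=-\sqrt{-1}\partial\mu_w$. Near $M_\infty$ the $2n$-form $e^{-\mu_w}\omega_U^n$ is locally pulled back from $\mathbb{CP}^n$, so it is closed. Suppose that the images of maps $s:M\to\mathbb{CP}^{N-1}$ converge to $M_\infty$ as sets and as currents. Their classes in the real homology of a semialgebraic neighborhood of $M_\infty$ are integral and converge. So they are eventually constant, and then
\begin{equation}\label{proj}
\int_Ms^*(e^{-\mu_w}\omega_U^n)=\mathcal F(w):=\int_{M_\infty}e^{-\mu_w}\omega_U^n\qquad\text{for all }w .
\end{equation}

Second, let $d=n$ in Lemma \ref{trop}. Since $Z_w$ lies in the kernel of $\ddb U_w$, we have $(\ddb U_w)^n=0$ near $\cC\setminus0$. Thus
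\[
\Theta_w=\sqrt{-1}\,\db U_w\wedge(\ddb U_w)^{n-1}
\]
is closed there. Let $\Vol(w)$ be its integral over the link of $\cC$. Suppose that $\cC$ is a metric cone which is a limit of manifolds as in Lemma \ref{cone} below, and that holomorphic maps $s$ on the balls $B(4)$ converge to its embedding. Fix $a>0$. Then eventually, for all $w$ near $w^*$ and all smooth domains with $B(a)\subset\Omega\subset B(3)$,
\begin{equation}\label{aff}
\int_{\partial\Omega}s^*\Theta_w=\Vol(w).
\end{equation}
Indeed, the integral cycles $s(\partial\Omega)$ are homologous near $\cC\setminus0$ to $-d\zeta\wedge s_*[B(4)]$, where $\zeta$ is a fixed cutoff function around $0$. These currents converge, so the previous argument applies.

\section{Proof of Proposition \ref{osc}}

In this section, integrals and norms of functions refer to $d\nu$, and $\|\cdot\|$ is the $L^2$-norm. We write $\hat f=f-\int f$, and put
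\[
P=|\nabla u|^2-\Delta u-\hat u,\qquad \ep(t)=\|Du\|,\qquad E(t)=A_\infty-A(t).
\]
By Lemma \ref{known}, $P$ is bounded. By Dini's theorem, $E\to0$ uniformly on $\cK$. The quadratic form $q(f)=\|\nabla f\|^2-\|\hat f\|^2$ is nonnegative by the weighted Poincar\'e inequality (cf. [TZ2]), and its polarization satisfies $q(u,f)=\int Pf$. From $\partial_tu=\Delta u+\hat u$ we get
\begin{equation}\label{ddt}
\frac d{dt}\int f=\int\big((\partial_t-\Delta)f+Pf\big).
\end{equation}
In particular $A'=q(u)$. The Bochner formula gives
\begin{equation}\label{Pevol}
(\partial_t-\Delta)P=P-|Du|^2+A'.
\end{equation}
Differentiating $\int P=0$, we find $\ep^2=\|P\|^2+q(u)$. Also $\|P\|^2=q(u,P)\le\sqrt{q(u)q(P)}$. Hence
\[
\frac d{dt}\|P\|^2\le-2q(P)+C\ep^2\le-\|P\|^2+Cq(u),
\]
and so
\begin{equation}\label{tail}
\|P(T)\|^2+\int_T^\infty\ep^2dt\ls E(T/2)+e^{-T/2}.
\end{equation}

\begin{lem}\label{loj1}
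There is $t_0$ such that $E(t)\ls\ep(t)$ for $t\ge t_0$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of time slices with $t_i\to\infty$ and $\ep/E\to0$. Take a limit $M_\infty$ as in Lemma \ref{known}(b). Since $\ep\to0$, it is a K\"ahler-Ricci soliton.

Let $Z=\nabla^{1,0}u$, and put $\cL=\nabla_Z+k\hat u$ on sections of $-kK_M$. This is a derivation. On holomorphic sections $\nabla_Z=\nabla_{Z-\bar Z}$, so $\cL$ is symmetric on them for the volume form $\omega^n$. Moreover $\db\cL s=\nabla_{\db Z}s$ for such sections. Let $s_a$ be an orthonormal eigenbasis for the compression of $\cL$ to $H^0(M,-mK_M)$, with eigenvalues $w_a$. We may assume $w\to w^*$. By H\"ormander's estimate and an integration by parts,
\begin{equation}\label{eig1}
\|\cL s_a-w_as_a\|_{W^{1,2}}\ls\ep .
\end{equation}
Apply Lemma \ref{trans} with $\rho(x)=e^{-x}$ and
\[
\mu^0=\hat u,\qquad \mu^1=s^*\mu_w,\qquad f=\rmax_a\frac{\log|s_a|^2+\alpha_a}m .
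\]
Its hypotheses follow from \eqref{eig1}, because the sections on which $f$ depends at a point are bounded below there. With \eqref{proj} we obtain
\begin{equation}\label{AF}
Ve^{A}=\int_Me^{-\hat u}\omega^n=\mathcal F(w)+O(\ep).
\end{equation}
In particular $\mathcal F(w^*)=Ve^{A_\infty}$.

We now find linear relations among the $w_a$. For monomials of the same degree, the symmetry of $\cL$ gives
\begin{equation}\label{res}
\langle w,k-k'\rangle\,(s^k,s^{k'})_{L^2}=O(\ep).
\end{equation}
Choose $s_0,\dots,s_n$ whose Wronskian $W\in H^0(M,-\ell K_M)$, $\ell=(n+1)m-1$, has a nonzero limit. On $-kK_M$, the operator $\cL+kP$ is the Lie derivative $Z-k\partial_jZ^j$, which acts on Wronskians by the Leibniz rule. Therefore
\[
\cL W=\sum_aW(s_0,\dots,\cL s_a,\dots,s_n)+PW=(w_0+\dots+w_n)W+O(\ep)
\]
in $L^2$. So the analogue of \eqref{res} holds for $W^m$ and the monomials of degree $\ell$.

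Let $\fa\subset\mathbb R^N$ be defined by the equations
\[
\langle w,k-k'\rangle=0,\qquad\text{resp.}\qquad m(w_0+\dots+w_n)=\langle w,k\rangle,
\]
imposed whenever $(s^k,s^{k'})_{L^2}$, resp. $(W^m,s^k)_{L^2}$, has a nonzero limit. Finitely many of them suffice. Thus $w^*\in\fa$ and $\dist(w,\fa)\ls\ep$.

For $w'\in\fa$, polynomials of different $w'$-weights are orthogonal on $M_\infty$. Hence the ideal of $M_\infty$ is $w'$-homogeneous, and $Z_{w'}$ is a vector field on $M_\infty$ with a lift to $-mK_{M_\infty}$. If this lift exceeds the canonical one by a constant $c$, then the limit of $W^m$ has weight $m(w_0'+\dots+w_n')-c$. So $c=0$. Thus $\mathcal F|_\fa$ is the convex functional of [TZ1] on a space of commuting vector fields, which contains the soliton field $Z_{w^*}$. The modified Futaki invariant of a possibly singular soliton vanishes [BW], so $w^*$ is a minimum point. Now \eqref{AF} gives $Ve^A\ge Ve^{A_\infty}-C\ep$, a contradiction.
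\end{proof}

By Lemma \ref{loj1} and \eqref{tail}, the function $y(T)=TE(T)$ satisfies $y(2T)^2\ls y(T/2)+1$. So it is bounded. Using \eqref{tail} again, and Moser's iteration for \eqref{Pevol}, we get
\begin{equation}\label{decay1}
\int_T^\infty\ep^2dt\ls T^{-1},\qquad \|P(T)\|+\sup_MP(T)\ls T^{-1/2}.
\end{equation}
This just fails to make $\ep$ integrable. However, $P$ is smaller than $\ep$.

\begin{lem}\label{sum1}
$\int_0^\infty\|P\|\,dt\ls1$.
\end{lem}

\begin{proof}
Solve $(\partial_t-\Delta+1)Q=2P$ with $Q(0)=P(0)$, and put $f=P-Q$. Both $Q$ and $f$ are bounded, and
\[
(\partial_t-\Delta)f=-f-|Du|^2+A',\qquad (\partial_t-\Delta)Q=Q+2f .
\]
For large $t$, \eqref{ddt} and \eqref{decay1} give
\[
\frac d{dt}\|f\|_{L^1}\le-\tfrac12\|f\|_{L^1}+2\ep^2,\qquad
\frac d{dt}\|f\|^2\le-\|f\|_{W^{1,2}}^2+C\ep^2 .
\]
So $\|f(T)\|^2+\int_T^\infty(\|f\|_{L^1}+\|f\|^2_{W^{1,2}})\,dt\ls T^{-1}$. By Nash's inequality, $\|f\|^{n+1}\ls\|f\|_{W^{1,2}}^n\|f\|_{L^1}$. Hence $\int_T^{2T}\|f\|\,dt\ls T^{-c}$.

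Let $b=\|\hat Q\|$. Then $|b-\|P\||\le\|f\|$, so $b(T)\ls T^{-1/2}$ and $\int_T^{2T}b\,dt\ls1$. Where $b>0$,
\[
b'\le-\frac{q(Q)}b+Ct^{-1/2}b+2\|f\| .
\]
It follows that $\int_T^{2T}q(Q)/b\ dt\ls T^{-c}$. On the other hand,
\[
b^2=q(u,Q)-\int\hat Qf\le\ep\sqrt{q(Q)}+b\|f\|,
\]
so $b\ls\|f\|+\ep^{2/3}(q(Q)/b)^{1/3}$. Since $\int_T^{2T}\ep\,dt\ls1$, H\"older's inequality yields $\int_T^{2T}b\,dt\ls T^{-c}$. Now sum over dyadic $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{osc}]
For $t\le1$, use the maximum principle. For $t\ge1$, Moser's iteration gives $\osc v(t)\ls\|\hat v(t-1)\|$. Hence, by \eqref{ddt},
\[
\frac d{dt}\|\hat v\|^2=-2q(v)+\int P\hat v^2\ls\|P(t)\|\,\|\hat v(t-1)\|^2 .
\]
The result follows from Lemma \ref{sum1} and Gronwall's inequality.
\end{proof}

\section{K\"ahler potentials on a neck}

In Sections 5--7, we assume the hypotheses of Proposition \ref{hess}. The logarithm of the scale now plays the role of time. ``At scale $t$'' means that distances, norms and integrals refer to $e^t\omega$. The ball of radius $R$ about $x_0$ at scale $t$ is $B_t(R)$, and $d$ is the distance to $x_0$. At scale $t$ we have $|\Ric|\le e^{-t}$, and $|\nabla\sigma|\le e^{-t/2}$ once $\sigma$ is renormalized at $x_0$.

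We need the following results of Donaldson and Sun [DS2, Section 2 and Appendix]. They are stated there for Einstein metrics. For bounded Ricci curvature see [DS1], [LS1], [LS2], and for (c) see also [MSY] and [LLX, Theorem 3.16].

\begin{lem}\label{cone}
(a) There is $r_0\gtrsim1$ such that $\omega=\ddb\varphi$ on $B(x_0,r_0)$, with $|\varphi|\ls1$.

(b) Suppose that a sequence of such manifolds, at scales tending to $\infty$, converges to a metric cone $\cC$ with vertex $\lim x_0$ and radius $r$. Then $\cC$ is a normal affine variety with a Ricci-flat K\"ahler cone metric, and the convergence is $C^{1,\alpha}$ on its regular part. Its coordinate ring is $\bigoplus_{\lambda\ge0}R_\lambda$, where $\nabla^{1,0}r^2$ acts on $R_\lambda$ with weight $\lambda$. Every element is a locally uniform limit of holomorphic functions on the sequence.

(c) The limit of $\sigma$ trivializes $-mK_\cC$, and $\cC$ is log terminal. Embed $\cC$ by homogeneous generators of weights $w^*$. Then $\Vol(w^*)$ is the volume $V(\cC)$ of $\{r<1\}$. If all $w_a>0$, $Z_w$ is tangent to $\cC$, and $\sigma^{-1}$ has weight $mn$ under $Z_w$, then $\Vol(w)\ge\Vol(w^*)$. The weights $w^*_a$ are algebraic numbers.
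\end{lem}

We take $r_0$ small. Let $G$ be the Dirichlet Green function of $B(x_0,r_0)$ with pole $x_0$, and put
\[
\beta=G^{-1/(n-1)},\qquad\theta=|\nabla\beta|^2/\beta,\qquad
\mathcal H^2=|D\beta|^2+|\ddb\beta-\theta\omega|^2 .
\]
On $B(x_0,r_0/2)$ we have $d^2\ls\beta\ls d^2$ and $\theta\ls1$, by the estimates of Li-Yau and Cheng-Yau. Since $G$ is harmonic, $\Delta\beta=n\theta$ and
\begin{equation}\label{flux}
\int_{\{\beta<s\}}\theta\,\omega^n=c_ns^n .
\end{equation}
Direct computation gives $|\nabla\theta|^2\ls\mathcal H^2/\beta$ and Colding's identity [Co]
\begin{equation}\label{colding}
\Delta(\theta G)=\beta^{-n}\big(\mathcal H^2+\Ric(\nabla\beta,\nabla\beta)\big).
\end{equation}
We consider integer scales $j\ge j_0$, with $j_0$ large and fixed. Let $\theta_j$ be the average of $\theta$ on $\{\beta<e^{-j}\}$. By \eqref{flux} it is bounded above and below. Put
\[
h_l^2=\int_{\{e^{-l-1}<\beta<e^{-l}\}}\beta^{-n}\mathcal H^2\,\omega^n .
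\]
Integrating \eqref{colding} against a cutoff function of $\log\beta$ shows that $\sum_lh_l^2\ls1$.

An \emph{$\eta$-neck} is a finite interval $I$ of scales such that $\sum_{l\in I}h_l^2\le\eta$, and along which the Bishop-Gromov volume ratio at $x_0$ changes by at most $\eta$. Any finite interval of scales is a union of at most $C(\eta)$ necks and single scales. For $j\in I$ put
\[
T_j=\dist(j,\mathbb Z\setminus I),\qquad
\ep_j^2=T_j^{-2}+\sum_{l\in I}\frac{h_l^2}{(1+|l-j|)^4}.
\]
Then $e^{-j/2}\ls\ep_j$ and $\ep_l\ls(1+|l-j|)^2\ep_j$. So $\ep_j$ dominates the averages of the $\ep_l$ with weights decaying exponentially in $|l-j|$, and also all terms of the form $e^{-cT_j}$. We use this freely. We always take $\eta$ small and $T_j\ge T_0$, where $T_0$ is large and may be increased finitely many times.

Put $\beta_j=e^j\beta/\theta_j$. By the Poincar\'e inequality, at scale $j$ and on any ball of fixed radius,
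\begin{equation}\label{betaj}
\|\theta-\theta_j\|_{L^2}+\|\ddb\beta_j-e^j\omega\|_{L^2}+\|D\beta_j\|_{L^2}\ls\ep_j .
\end{equation}
In particular $|\theta_{j+1}-\theta_j|\ls\ep_j$. We integrate \eqref{colding} against a cutoff function again, and replace $\theta$ by its average at the two ends. This gives
\begin{equation}\label{mono}
\sum_{l=j}^kh_l^2\ls|\theta_k-\theta_j|+\ep_j+\ep_k .
\end{equation}
If $\eta\to0$ and $T_j\to\infty$, then the manifolds at scale $j$ subconverge to a cone [CC]. The rescaled Green functions converge to a harmonic function comparable to $r^{2-2n}$, hence to a multiple of it. So $\beta_j\to r^2$.

\begin{lem}\label{pot}
There are functions $\psi_j=e^j\varphi-\re H_j$ on $B_j(100)$, with $H_j$ holomorphic, such that $\psi_j(x_0)=0$ and $\|\psi_j-\beta_j\|_{W^{2,2}}\ls\ep_j$.
\end{lem}

\begin{proof}
For every scale $j$, let $\delta_j$ be the distance in $L^2(B_j(200))$ from $e^j\varphi-\beta_j$ to the real parts of holomorphic functions. Then $\delta_{j_0}\ls1$ and $\delta_{j+1}\ls\delta_j+1$. We claim that for some $\eta_0$, on $\eta$-necks with $\eta\le\eta_0$,
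\begin{equation}\label{contr}
\delta_{j+2}\le\tfrac12\delta_j+C\ep_j .
\end{equation}
Otherwise \eqref{contr} fails along a sequence converging to a cone, with $\ep_j/\delta_j\to0$. Divide the minimizers by $\delta_j$. By \eqref{betaj} they subconverge in $L^2_{loc}$ to a harmonic function which is pluriharmonic on the regular part. If $f$ is one of its homogeneous components, of degree $\lambda>0$, then $H=(\nabla^{1,0}r^2)f$ is holomorphic and $\lambda f=2\re H$. By Lemma \ref{cone}(b), $\delta_{j+2}/\delta_j\to0$. This proves the claim.

Decomposing into $\eta_0$-necks, we get $\delta_j\ls1$ for all $j$. Iterating \eqref{contr} then gives $\delta_j\ls\ep_j$, with a constant independent of $\eta$. The $W^{2,2}$-bound follows from \eqref{betaj} and the Bochner formula. Finally $\Delta(\psi_j-\beta_j)=n(1-\theta/\theta_j)$, so
\[
|\psi_j(x_0)|\ls\ep_j+\int_{B_j(1)}d^{2-2n}|\theta-\theta_j|\ls\ep_j .
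\]
We subtract this constant.
\end{proof}

For real $t\in[j,j+1]$, define $\psi_t$ by requiring $e^{-t}\psi_t$ to be affine in $t$. By Lemma \ref{pot} and the gradient estimate, $\psi_{j+1}-e\psi_j$ and $R_t:=\partial_t\psi_t-\psi_t$ are of the form
\begin{equation}\label{gauge}
\re H,\qquad H\text{ holomorphic},\quad H(x_0)=0,\quad |\nabla H|\ls\ep_j .
\end{equation}
At scale $t$, write $\psi=\psi_t$ and $\ep=\ep_j$, and put
\[
Z=Z_t=\nabla^{1,0}\psi,\qquad P=P_t=|\nabla\psi|^2-\psi .
\]
Sublevel sets of $\psi$ are taken in $B_t(50)$. Since $\ddb\psi$ is the metric,
\begin{equation}\label{Pid}
\partial P=\iota_ZD\psi,\qquad\Delta P=|D\psi|^2+\Ric(\nabla\psi,\nabla\psi).
\end{equation}
We have $|\nabla\beta_j|^2=\beta_j\theta/\theta_j$ at scale $j$. Also $\psi-e^{t-j}\beta_j$ is Lipschitz and is $O(\ep)$ in $L^2$. With the mean value inequality for $P$, we get on $B_t(50)$
\begin{equation}\label{psi}
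\begin{gathered}
|\nabla\psi|\ls1,\qquad\|D\psi\|_{L^2}+\|P\|_{W^{1,2}}\ls\ep,\qquad P\le C\ep,\\
|\psi-d^2|\le10^{-2},\qquad\psi\ge cd^2-C\ep^{1/(n+1)} .
\end{gathered}
\end{equation}
Let $d\Sigma$ be the quotient of the volume form by $d\psi$. Integrating $\Delta\psi=n$ gives
\begin{equation}\label{area}
n\vol\{\psi<a\}=\int_{\{\psi=a\}}(a+P)\,d\Sigma .
\end{equation}
So $a^{-n}\vol\{\psi<a\}$ varies by $O(\ep)$ on $[1/4,1]$. Comparing a smooth average in $a$ with \eqref{flux}, we find
\begin{equation}\label{Vj}
a^{-n}\vol\{\psi<a\}=V_j+O(\ep),\qquad V_j:=c_n\theta_j^{n-1}.
\end{equation}

\section{Estimates for the volume ratio}

The following is the local analogue of Lemma \ref{loj1}. A neck has two ends, so we need an estimate from both sides.

\begin{prop}\label{loj2}
Consider a sequence of necks and scales $j$, with $\eta\to0$ and $T_j\to\infty$, converging to a cone $\cC$. Then $|V_j-V(\cC)|\ls\ep_j$ along a subsequence.
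\end{prop}

We relabel the scales so that $j=0$, and put $\ep=\ep_j$ and $T=[T_j/4]$. All statements are meant for large indices of the sequence. Let $\|\cdot\|_l$ be the norm of $L^2(B_l(10))$ at scale $l$. On a cone, $\|f\|^2_{l+1}=e^{-\lambda}\|f\|_l^2$ for $f\in R_\lambda$. The next lemma adapts the arguments of [DS2, Section 3].

\begin{lem}\label{three}
All limit cones at scales in $[-T,2T]$ have the same weights, with multiplicities. Let $\lambda>0$ not be a weight, and let $l_0\in\{-T,0\}$. Let $\cP$ be spaces of holomorphic functions on $B_{l_0}(100)$ converging to the space $R_{<\lambda}$ of the limit cone. Then:

(a) $\|p\|_{l+1}^2\ge e^{-\lambda}\|p\|_l^2$ for $p\in\cP$ and $l_0\le l\le2T$. At any sequence of scales in this range, $\cP$ converges to $R_{<\lambda}$.

(b) Let $l_0=0$, and let $f$ be a uniformly convergent sequence of holomorphic functions on $B_0(50)$. Then there are $p\in\cP$, converging to the component of $\lim f$ in $R_{<\lambda}$, with $\|f-p\|_l^2\ls e^{-\lambda l}$ for $0\le l\le T$. The same $p$ works for all $\lambda$ in a given gap of the weights.
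\end{lem}

\begin{proof}
By Lemma \ref{cone}(b), the singular values of the restriction map from $\|\cdot\|_l$ to $\|\cdot\|_{l+1}$ converge to the numbers $e^{-\lambda_k/2}$, where $\lambda_k$ are the weights. Consecutive scales have the same limit. So the possible values of $\lambda_k$ form an interval. As they are algebraic, it is a point.

If a holomorphic function satisfies $\|f\|_{l+1}^2\ge e^{-\lambda}\|f\|_l^2$, then it satisfies the same inequality at the next scale. Otherwise, by the logarithmic convexity of the norms on a cone, a normalized limit would be homogeneous of weight $\lambda$. This gives the inequality in (a). The convergence follows by counting dimensions.

For (b), choose $p$ so that $g=f-p$ is orthogonal to $\cP$ for $\|\cdot\|_{2T}$. Suppose that $g\neq0$ and $\|g\|_{l+1}^2\ge e^{-\lambda}\|g\|^2_l$ for some $l\le T$. Then $g/\|g\|_{2T}$ subconverges at scale $2T$ to a unit element of $R_{<\lambda}$, which contradicts (a). Hence $\|g\|_l^2\le e^{-\lambda l}\|g\|_0^2$ for $l\le T$. So no limit of $g/\max(1,\|p\|_0)$ has a component in $R_{<\lambda}$. It follows that $p$ is bounded and has the stated limit.
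\end{proof}

\begin{proof}[Proof of the lower bound in Proposition \ref{loj2}]
Choose a non-weight $\Lambda$ such that $R_{<\Lambda}$ generates the ring of $\cC$, and let $\Lambda_+$ be the next weight. Take $\cP\ni1$ as in Lemma \ref{three}, with $\lambda=\Lambda$ and $l_0=-T$. Put
\[
e_l=\sup\{\dist_{\|\cdot\|_l}(Z_ls,\cP):\ s\in\cP,\ \|s\|_l=1\}\ls1 .
\]
For such an $s$, we have $\|\db(Z_ls)\|_l\ls\ep_l$. By H\"ormander's estimate on $\{\psi_l<25\}$,
\[
Z_ls=p+g+O(\ep_l)\quad\text{in }L^2(B_l(4)),
\]
where $p\in\cP$, and $g$ is holomorphic of norm $O(e_l+\ep_l)$. Fix a large integer $k$. By compactness, the $\|\cdot\|_{l+k}$-distance from $g$ to $\cP$ is at most $Ce^{-\Lambda_+k/2}\|g\|_{L^2(B_l(4))}$, with $C$ independent of $k$. On the other hand $\|s\|_{l+k}\ge e^{-\Lambda k/2}$, and $Z_{l+k}-Z_l=O(\ep_l)$ by \eqref{gauge}. Thus $e_{l+k}\le\frac12e_l+C\ep_l$, and so $e_0\ls\ep$.

We now work at scale $0$. On holomorphic functions, $Z=Z-\bar Z$ is symmetric for the inner product $(f,g)=\int f\bar g\,(1-\psi)_+^3$. Let $1,s_1,\dots,s_N$ be an orthogonal eigenbasis of its compression to $\cP$, with the $s_a$ of unit norm and with eigenvalues $w_a$. The $s_a$ subconverge to homogeneous generators, and $w\to w^*$. Since $e_0\ls\ep$ and $\db(Zs_a)=O(\ep)$ in $L^2$,
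\begin{equation}\label{eig2}
\|Zs_a-w_as_a\|_{W^{1,2}(B_0(5))}\ls\ep .
\end{equation}
For $I=\{a_1,\dots,a_n\}$ put $w_I=\sum_{a\in I}w_a$ and
\[
J_I=\big\langle\sigma,(ds_{a_1}\wedge\dots\wedge ds_{a_n})^{\otimes m}\big\rangle .
\]
Since $\nabla_Z\partial s=\partial(Zs)-\partial s$, we have $ZJ_I=m(w_I-n)J_I+O(\ep)$ in $L^2$.

Choose $I$ such that $J_I$ has a nonzero limit. Define an affine space $\fa$ as in Lemma \ref{loj1}, using all pairs of monomials, and using $J_I$ and $m(w_I-n)$ in place of $W^m$ and its weight. As there, $w=w'+O(\ep)$ with $w'\in\fa$, and $Z_{w'}$ is tangent to $\cC$. The limit of $J_I$ has weight $m(w_I'-n)$, so $\sigma^{-1}$ has weight $mn$. By Lemma \ref{cone}(c), $\Vol(w')\ge V(\cC)$.

Normalize $\alpha$ so that $e^{U_{w^*}}\ge2r^2$ on $\cC$, and put $U=U_{w'}\circ s$. Take $\rho\in C_c^\infty(1/2,1)$ with $\int\rho\,d(x^n)=1$. By \eqref{psi} and \eqref{eig2}, Lemma \ref{trans} applies on $B_0(3)$ with $\mu^0=\psi$, $\mu^1=e^U$ and $f=e^U-\psi$. Using \eqref{Vj}, and then \eqref{aff} on the level sets of $U$, we get
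\[
V_0+O(\ep)=\int\rho(e^U)\,d(e^{nU})\wedge s^*\Theta_{w'}=\Vol(w')\ge V(\cC).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the upper bound in Proposition \ref{loj2}]
Now $w$ denotes the exact weights $w^*$. By Lemma \ref{three}(b), we can choose new functions $s_a$, converging to the generators, such that for each fixed $\gamma>0$
\begin{equation}\label{fast}
\|s_a\|_l^2\ls e^{-(w_a-\gamma)l},\qquad0\le l\le T .
\end{equation}
Subtracting $s_a(x_0)$ preserves this, so we assume $s(x_0)=0$. Fix a monomial basis of the ring of $\cC$. Let $\cP_\lambda$ be the span of the corresponding monomials $s^k$ of weight less than $\lambda$. Put
\[
U=U_w\circ s,\qquad S=cT,\qquad E=\{U<-S\}\cap B_0(2),
\]
where $c$ is small. Note that $1/S\ls\ep$.

\emph{Step 1. $E\subset B_{S/K-C}(2)$ for some $K$ independent of $c$.}
There is a non-weight $\Lambda$ with the following property. For $0\le l\le T$ and $x\in B_l(2)\setminus B_{l+1}(2)$, some nonzero $p\in\cP_\Lambda$ satisfies $|p(x)-p(x_0)|\ge\Lambda^{-1}\|p\|_l$. Indeed, otherwise a diagonal argument and Lemma \ref{three}(a) give a limit cone on which no regular function separates a certain point from the vertex. Since $\|p\|_l^2\ge e^{-\Lambda l}\|p\|_0^2$, we get $|s(x)|^2\gtrsim e^{-\Lambda l}$. Thus $U(x)\ge-Kl-C$, as required.

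\emph{Step 2. Every holomorphic function $f$ on $E$ satisfies}
\begin{equation}\label{mv}
|f(x_0)|^2\ls e^{nS}\int_E|f|^2 .
\end{equation}
Define $J_I$ with the new $s_a$, and let $\lambda=m(w_I-n)$. We claim that $|J_I|^2\ls e^{-\lambda S}$ on $E$. We may assume $\lambda>0$. Choose $\delta>0$ so that $[\lambda-\delta,\lambda)$ contains no weight, and a non-weight $\Lambda'>(K+1)\lambda$. By Lemma \ref{three}(b),
\[
J_I=p+p'+g,\qquad p\in\cP_{\lambda-\delta},\qquad\|g\|_l^2\ls e^{-\Lambda'l},
\]
where $p'$ is a bounded combination of monomials of weight at least $\lambda$. By \eqref{fast} and the gradient estimate, the squared norms of $J_I$, $p'$ and $g$ at scale $T$ are $O(e^{-(\lambda-\delta/2)T})$. Lemma \ref{three}(a) then gives $\|p\|_0^2\ls e^{-\delta T/2}$. On $E$ we have $|s_a|^2\ls e^{-w_aS}$, so $|p'|^2\ls e^{-\lambda S}$. The same bound holds for $g$ by Step 1, and for $p$ if $c$ is small. This proves the claim.

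The map $\tilde s=(e^{w_aS/2}s_a)$ is proper from $E$ to the fixed domain $\{U_w<0\}$, and $\tilde s(x_0)=0$. It is finite, since $\psi$ is strictly plurisubharmonic. By the claim, $(\ddb|\tilde s|^2)^n\ls e^{nS}(\ddb\psi)^n$. Now \eqref{mv} follows from Lelong's mean value inequality on analytic sets.

\emph{Step 3. Convexity of Bergman kernels.}
Choose a regular value $a\in(1/2,1)$ of $\psi$ with $\int_{\{\psi=a\}}|P|\,d\Sigma\ls\ep$. Rescaling by a bounded factor, we may assume $a=1$. Let $\Omega=\{\psi<1\}$. By \eqref{area} and \eqref{Vj},
\[
\vol\Omega=V_0+O(\ep),\qquad\int_{\partial\Omega}d\Sigma=nV_0+O(\ep).
\]
By \eqref{aff}, the smooth function $U_S=\rmax(U,-S)$ has Monge-Amp\`ere mass exactly $V(\cC)$ on $\Omega$. The domain $\Omega$ is strictly pseudoconvex. So by [GL] there is a strictly plurisubharmonic $\Phi\in C^\infty(\overline\Omega)$ with
\[
(\ddb\Phi)^n=(\ddb(U_S+\tau\psi))^n,\qquad\Phi|_{\partial\Omega}=0 .
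\]
We take $\tau>0$ so small that the total mass is at most $V(\cC)+\ep$. Write $d\Phi=\gamma\,d\psi$ on $\partial\Omega$, where now $\gamma$ is a positive function. By Stokes' theorem,
\begin{equation}\label{mass}
\int_{\partial\Omega}\gamma^n|\nabla\psi|^2d\Sigma\le n(V(\cC)+\ep).
\end{equation}
By the comparison principle $|\Phi-U_S|\ls1$, so $E\subset\{\Phi<-S+C\}$.

The volume form $d\mu=|\sigma|^{-2/m}(\ddb\psi)^n$ is Ricci-flat, and its density is $1+O(\ep)$. Let
\[
\mathcal B(y)=\sup\Big\{|f(x_0)|^2:\ f\text{ holomorphic on }\{\Phi<-y\},\ \int_{\{\Phi<-y\}}|f|^2d\mu\le1\Big\}.
\]
The domain $\{(x,\zeta):\Phi(x)+\re\zeta<0,\ \re\zeta>0\}$ is Stein. By Berndtsson's theorem ([Be]; see [GZ] for manifolds), the logarithm of its fibrewise Bergman kernel is plurisubharmonic. Thus $\log\mathcal B$ is convex on $[0,S-C]$. We have $\mathcal B(0)\ge1/\mu(\Omega)$, and $\mathcal B(S-C)\ls e^{nS}$ by \eqref{mv}. Hence $(\log\mathcal B)'(0)\le n+C\ep$.

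Let $f$ be extremal for $\mathcal B(0)$, normalized by $f(x_0)=1$. It is smooth on $\overline\Omega$. Using it as a competitor for small $y$, we get
\begin{equation}\label{slope}
\int_{\partial\Omega}|f|^2\gamma^{-1}d\Sigma\le nV_0+C\ep .
\end{equation}

\emph{Step 4. Jensen's inequality.}
Let $\fm\,d\Sigma$ be the harmonic measure of $\Omega$ at $x_0$. On $\{\psi\ge1/2\}$, the Green function of $\Omega$ is bounded by the superharmonic function $C(1-\psi)$. So $\fm\ls|\nabla\psi|^2\ls1$.

Glue $\beta_0^{1-n}$ near $x_0$ to $\psi^{1-n}$ on $\{\psi\ge1/2\}$ by a cutoff function of $\psi$. Note that $\Delta\psi^{1-n}=n(n-1)\psi^{-n-1}P$. By Lemma \ref{pot}, the Laplacian of the glued function is a point mass at $x_0$ plus $O(\ep)$ in $L^1$. Apply Green's formula to this function minus $1$ and an arbitrary bounded harmonic function. We get
\[
\|nV_0\fm-|\nabla\psi|^2\|_{L^1(d\Sigma)}+\|nV_0\fm-1\|_{L^1(d\Sigma)}\ls\ep .
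\]
Since $\log x\le x-1$, it follows that
\[
\int\fm\log(nV_0\fm)\,d\Sigma\le C\ep,\qquad
\int\fm\log\frac{nV_0\fm}{|\nabla\psi|^2}\,d\Sigma\le C\ep .
\]
Also $\int\fm\log|f|^2d\Sigma\ge0$. Put $\Gamma=\int\fm\log\gamma\,d\Sigma$. Jensen's inequality for the harmonic measure turns \eqref{slope} and \eqref{mass} into
\[
\Gamma\ge-C\ep,\qquad n\Gamma+\log V_0\le\log V(\cC)+C\ep .
\]
Therefore $V_0\le V(\cC)+C\ep$.
\end{proof}

\begin{cor}\label{decay2}
If $\eta$ is small enough, then $\sum_{T_j\ge S}\ep_j^2\ls S^{-1}$ on every $\eta$-neck.
\end{cor}

\begin{proof}
The set of limit cones is compact. By Proposition \ref{loj2}, each such cone $\cC$ has a Gromov-Hausdorff neighborhood on which $|V_j-V(\cC)|\ls\ep_j$, once $\eta$ is small and $T_j$ is large. Take a finite cover. Then $V_j$ lies within $C\ep_j$ of a fixed finite set. Since $|V_{j+1}-V_j|\ls\ep_j$ is small, the nearest element does not depend on $j$. So $|\theta_j-\theta_k|\ls\ep_j+\ep_k$.

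Put $D(S)=\sum_{T_l\ge S}h_l^2$. Apply \eqref{mono} with $T_j=T_k$, square, and sum over $S\le T_j\le2S$. This gives
\[
SD(2S)^2\ls\sum_{T_j\ge S}\ep_j^2\ls D(S/2)+S^{-1}.
\]
As in Section 4, $SD(S)$ is bounded, and the corollary follows.
\end{proof}

\section{Proof of Proposition \ref{hess}}

We fix $\eta$ and work on a neck, at a scale $t\in[j,j+1]$. Put $\Omega_t=\{\psi_t<1\}$ and
\[
\chi_0=(1-\psi)_+^3,\qquad\chi_1=3(1-\psi)_+^2,\qquad\chi_2=6(1-\psi)_+ .
\]
We recall the twisted H\"ormander estimate ([De], [GZ]). On a Stein manifold, let $a,b$ be bounded positive smooth functions, and let $\varpi$ be a weight such that
\[
\mathcal R=a(\ddb\varpi+\Ric)-\ddb a-b^{-1}\sqrt{-1}\partial a\wedge\db a>0 .
\]
Then $\db f=g$ is solvable for $\db$-closed $g$, with $\int(a+b)^{-1}|f|^2e^{-\varpi}\le\int|g|^2_{\mathcal R}e^{-\varpi}$. Take $a=1-\psi$, $b=a/3$ and $e^{-\varpi}=a^3$ on $\Omega_t$. Then $\mathcal R=4\ddb\psi+a\Ric$. So the Hermitian form
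\[
q(f)=(1+Ce^{-j})\int\chi_0|\db f|^2-\int\chi_1|f-\Pi f|^2
\]
is nonnegative, where $\Pi$ is the Bergman projection of $L^2(\Omega_t,\chi_1)$.

\begin{lem}\label{near}
Let $v$ be a real harmonic function on $\Omega_t$ with $\int\chi_1v^2=1$ and $\Pi v=0$. Put
\[
Y=\int v^2\big(\chi_2\psi-(n+2)\chi_1\big)\in(-\infty,\infty].
\]
Then $Y\ge-C\ep$ and $\int\chi_2v^2\ls1+Y$. If $\max(Y,\ep)\le y\le1$, then:

(a) $-Y\le\int\chi_2v^2P+Ce^{-j}$;

(b) $\int\chi_2v^2f\ls y^c$ whenever $f\le1$ and $\|f\|_{L^1}\le y$;

(c) $|\int\chi_2v^2H|\ls y^c$ whenever $H$ is holomorphic on $B_t(5/4)$, $H(x_0)=0$ and $|\nabla H|\le1$;

(d) $|\int\chi_1vP|\ls\ep y^c$.
\end{lem}

\begin{proof}
Clearly $\int\chi_2v^2\ls1+\max(Y,0)$. If this is finite, then
\[
2\int\chi_0|\nabla v|^2=\int v^2\Delta\chi_0=Y+2+\int\chi_2v^2P .
\]
Since $q(v)\ge0$ and $P\le C\ep$, we obtain $Y\ge-C\ep$, (a), and $q(v)\ls y$.

For the rest we may assume that $y$ is small. Put $\delta=y^{c_0}$, where $c_0\le1/(n+1)$ is so small that $\delta^{-K}y^{1/8}\le\delta$ for all exponents $K$ below. On $\{\psi\le1-\delta/2\}$, interior estimates bound $|v|$, $|\nabla v|$ and $\|\nabla^2v\|_{L^2}$ by $C\delta^{-K}$. For $f$ with compact support, integration by parts gives
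\[
q(v,f)=\int\chi_1(\bar Zv-v)\bar f+O(e^{-j}\|\db f\|_{L^2}).
\]
Moreover $|q(v,f)|\ls\sqrt y\,\|\db f\|_{L^2}$ by the Cauchy-Schwarz inequality. Taking for $f$ a cutoff of $\bar Zv-v$, we get
\begin{equation}\label{hom}
\|\bar Zv-v\|_{L^2(\{\psi\le1-\delta\})}\ls\delta^{-K}y^{1/4}.
\end{equation}

Let $\varrho(x)$ vanish for $x\ge1-\delta$ and have $C^1$-norm at most $\delta^{-K}$ on $[-1,1]$. Put $[\varrho]=\int_0^1\varrho x^{n+1}dx$. Fix a bump function $\varrho_\delta\ge0$, supported in $[\delta,2\delta]$, with $[\varrho_\delta]=1$. The function
\[
\rho(x)=\int_0^1(\varrho-[\varrho]\varrho_\delta)(\tau x)\,\tau^{n+1}d\tau
\]
vanishes for $x\ge1-\delta$ and satisfies $x\rho'+(n+2)\rho=\varrho-[\varrho]\varrho_\delta$. Let $H$ be holomorphic with $|H|\ls1$. Integrate the divergence of $\rho(\psi)v^2H\bar Z$, and use $\bar Z\psi=\psi+P$ and \eqref{hom}. The result is
\begin{equation}\label{rad}
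\int\varrho(\psi)v^2H=[\varrho]\int\varrho_\delta(\psi)v^2H+O(\delta).
\end{equation}
With $H=1$ and a fixed bump function $\varrho$, this shows that $\int\varrho_\delta(\psi)v^2\ls1$.

Let $\zeta(\psi)$ be a cutoff function equal to $1$ for $\psi\le1-2\delta$ and to $0$ for $\psi\ge1-\delta$. Regarding the $\chi_i$ as functions of $x=\psi$, we have $[\chi_2x-(n+2)\chi_1]=0$. So by \eqref{rad}, inserting $\zeta$ in the integral defining $Y$ gives $O(\delta)$. Hence
\begin{equation}\label{layer}
\int(1-\zeta)\chi_2v^2\ls\delta .
\end{equation}
Now (b) follows from \eqref{layer} and the interior bound for $v$. By \eqref{psi}, $|H|\ls\sqrt\delta$ on $\{\psi\le2\delta\}$ in the situation of (c). So (c) follows from \eqref{layer} and \eqref{rad} with $\varrho=\zeta\chi_2$.

For (d), let $\varrho=\zeta\chi_1$, $\varrho_1(x)=\int_x^1\varrho$ and $\varrho_2(x)=\int_x^1\varrho_1$. We integrate by parts, using \eqref{Pid}, $\Delta\psi=n$ and $\Delta v=0$. In a unitary frame,
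\begin{align*}
\int\varrho P\,\bar Zv&=\int\varrho_1P_kv_{\bar k}=\int\varrho_2\psi_{kl}v_{\bar k\bar l}+O(\delta^{-K}e^{-j}),\\
\int\varrho_2|Dv|^2&=\int\varrho\,(Zv-v)\,\bar Zv+O(\delta^{-K}e^{-j}).
\end{align*}
By \eqref{hom}, the second integral is $O(\delta^2)$. So the first is $O(\ep\delta)$, and then so is $\int\varrho Pv$. The remaining part of $\int\chi_1vP$ is $O(\ep\sqrt\delta)$ by \eqref{layer}.
\end{proof}

For a real function $v$, define the seminorm
\[
N_t(v)=e^t\inf_H\Big(\int_{\Omega_t}\chi_1(v-\re H)^2\Big)^{1/2},
\]
where $H$ runs over the holomorphic functions on $\Omega_t$. The infimum is attained. Suppose that $v$ is harmonic on $B_j(2)$ and $N_t(v)\neq0$. Let $v_t$ be the normalized minimizer. Lemma \ref{near} applies to it.

We use the minimizer at $t$ as a competitor at later scales. Since $\partial_t\psi=\psi+R_t>0$ where $\psi\ge1/2$, the function $e^{-Ct}N_t(v)$ is nonincreasing. By Fatou's lemma, for almost every $t$,
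\begin{equation}\label{dN}
\frac d{dt}\log N_t(v)^2\le-Y-\int\chi_2v_t^2R_t\le-\frac Y2+C\ep .
\end{equation}
The middle term is read as $-\infty$ if $Y=\infty$. By the monotonicity just noted, this inequality may be integrated.

Let $\tilde P_l$ be the harmonic function on $B_l(20)$ with the boundary values of $P_l$, and put $b_l=N_l(e^{-l}\tilde P_l)\ls\ep_l$. By \eqref{Pid} and \eqref{psi}, $P_l-\tilde P_l$ is $O(\ep_l^2)$ in $L^1$ and $O(\ep_l)$ in $W^{1,2}$. By Nash's inequality, it is $O(\ep_l^{1+c})$ in $L^2$.

For $t\in[l,l+2]$ we have $\psi_t=e^{t-l}\psi_l+\re H$, with $H$ as in \eqref{gauge}. Hence
\[
P_t=e^{t-l}P_l+\re(Z_lH-H)+O(\ep_l^2).
\]
By H\"ormander's estimate, $Z_lH$ differs from a holomorphic function by $O(\ep_l^2)$ in $L^2(B_l(4))$. Also $|Z_lH|\ls\ep_l(d+\ep_l)^{1/2}$, because $|\nabla\psi_l|^2\le\psi_l+C\ep_l$. The mean value inequality on a ball of radius $\ep_l^c$ shows that this holomorphic function is $O(\ep_l^{1+c})$ at $x_0$. Therefore, on $B_l(3)$,
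\begin{equation}\label{Pt}
P_t=e^{t-l}\tilde P_l+\re H_1+f,\qquad f\le C\ep_l,\quad\|f\|_{L^2}\ls\ep_l^{1+c},
\end{equation}
with $H_1$ as in \eqref{gauge}.

Take $t=l+1$. The harmonic function $\tilde P_{l+1}-e\tilde P_l-\re H_1$ is $O(\ep_l^{1+c})$ on $B_l(2)$. We evaluate at $x_0$ and iterate towards larger $l$. This gives
\begin{equation}\label{centre}
|\tilde P_l(x_0)|+|b_{l+1}-N_{l+1}(e^{-l}\tilde P_l)|\ls\ep_l^{1+c}.
\end{equation}

\begin{lem}\label{sum2}
$\sum_{T_l\ge T_0}(b_l+\ep_l^{1+c})\ls1$.
\end{lem}

\begin{proof}
Consider one of the at most two intervals on which $S\le T_l\le2S$. By Corollary \ref{decay2}, on it
\[
\ep_l\ls S^{-1/2},\qquad\sum\ep_l\ls1,\qquad\sum\ep_l^{1+c}\ls S^{-c}.
\]
For $t\in[l,l+1]$ put $b(t)=N_t(e^{-l}\tilde P_l)$. By \eqref{Pt} and Lemma \ref{near}(d),
\[
b(t)=\int\chi_1v_tP_t+O(\ep_l^{1+c})\ls\ep_l\max(Y,\ep_l)^c .
\]
So $Y\ge c(b/\ep_l)^K-C\ep_l$. By \eqref{dN}, $b'\le-cb^{K+1}\ep_l^{-K}+C\ep_l^2$. Since $b(t)\gtrsim b(l+1)$, integration and \eqref{centre} give
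\[
c\,b_{l+1}^{K+1}\ep_l^{-K}\le b_l-b_{l+1}+C\ep_l^{1+c}.
\]
The sum of the right side over the interval is $O(S^{-c})$. By H\"older's inequality,
\[
\sum b_{l+1}\le\Big(\sum b_{l+1}^{K+1}\ep_l^{-K}\Big)^{\frac1{K+1}}\Big(\sum\ep_l\Big)^{\frac K{K+1}}\ls S^{-c}.
\]
Now sum over dyadic $S$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hess}]
We first show that, for $v$ harmonic on $B_j(2)$,
\begin{equation}\label{step}
N_{j+1}(v)\le(1+Cb_{j-1}+C\ep_j^{1+c})N_j(v).
\end{equation}
If $Y\ge C_1\ep$ with $C_1$ large, the derivative in \eqref{dN} is negative. Otherwise, by Lemma \ref{near}(a), it is at most
\[
\int\chi_2v_t^2(P_t-R_t)+Ce^{-j}.
\]
On $B_{j-1}(0.9)\supset B_t(1.4)$, we can write $\tilde P_{j-1}=\re H_2+O(b_{j-1})$ with $H_2$ holomorphic. Then $|\nabla H_2|\ls\ep$ on $B_t(5/4)$. By \eqref{centre}, $|\re H_2(x_0)|\ls b_{j-1}+\ep^{1+c}$. So \eqref{Pt} with $l=j-1$ gives
\[
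P_t-R_t=O(b_{j-1}+\ep^{1+c})+\re H_3+f,
\]
with $H_3$ as in \eqref{gauge}. By Lemma \ref{near}(b) and (c) with $y=\ep^c$, the last two terms contribute at most $C\ep^{1+c}$. This proves \eqref{step}.

Now let $v$ be any function with $|v|+|\Delta v|+|\nabla\Delta v|\le1$ on $B(x_0,1)$. Subtracting a bounded multiple of $\varphi$, we may assume $\Delta v(x_0)=0$. Then $v$ differs from its harmonic replacement on $B_j(2)$ by $O(e^{-3j/2})$. So \eqref{step} holds for $v$ with an additional term $Ce^{-j/2}$. By Lemma \ref{sum2}, $1+N_j(v)$ increases by at most a bounded factor across the part $T_j\ge T_0$ of a neck.

At an arbitrary scale, put $N_j'=e^j\inf_H\|v-\re H\|_{L^2(B_j(1))}$. Then $N'_{j_0}\ls1$ and $N'_{j+1}\ls N_j'$. On a neck we also have $N'_{j+1}\ls N_j(v)\ls N'_{j-1}$. Any interval $[j_0,J]$ consists of a bounded number of necks and single scales. Hence $N_J'\ls1$ for all $J$. Since $x_0$ is a smooth point, $|\ddb v|(x_0)\ls\liminf_{J\to\infty}N_J'$. The proposition is proved.
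\end{proof}

\section{Proof of Theorem \ref{th1} and Theorem \ref{th2}}

In this section, $\|\cdot\|$ is the supremum norm. Let $t\ge1$, and let $k\ge\max(k_0,\|\Ric(\omega_t)\|)$ be an integer. If $k_0$ is large, then by Lemma \ref{known} the metric $k\omega_t$ satisfies the hypotheses of Proposition \ref{hess} at every point, with uniform $\kappa$ and $m$. Averaging $\Delta v$ against a cutoff function on a ball of radius $k^{-1/2}$ gives
\[
\|\Delta v\|\ls k^{1/2}\|\nabla v\|+k^{-1/2}\|\nabla\Delta v\| .
\]
So, with respect to $\omega_t$ and with a constant independent of $k$,
\begin{equation}\label{scaled}
\|\ddb v\|\ls k^{1/2}\|\nabla v\|+k^{-1/2}\|\nabla\Delta v\| .
\end{equation}
Along the flow, $|\nabla f|^2$ is a subsolution of the heat equation whenever $f$ is a solution. Bernstein's method and Duhamel's formula therefore give, for any function $f$ and $0<\tau\le1$,
\begin{equation}\label{grad}
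\|\nabla f(t)\|\ls\tau^{-1/2}\|f(t-\tau)\|+\tau^{1/2}\sup_{[t-\tau,t]}\|(\partial_t-\Delta)f\| .
\end{equation}

\begin{lem}\label{ric}
$|\Ric(\omega_t)|\ls1$ along all flows starting in $\cK$.
\end{lem}

\begin{proof}
This is clear for $t\le1$. Suppose that the maximum $K$ of $\|\Ric\|$ over $[0,t]$ is large and is attained at $t\ge1$. We have $(\partial_t-\Delta)\Delta u=\Delta u-|\ddb u|^2$. So \eqref{grad} with $\tau=K^{-2}$ gives $\|\nabla\Delta u(t)\|\ls K$. Now apply \eqref{scaled} to $u$ with $K\le k\le2K$. We get $K\ls K^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $v$ solve \eqref{lin} along $\omega_t^s$. For $t\le1$ the curvature is bounded, and $\|\ddb v\|\ls\delta$ by the maximum principle. Also $\osc\phi\ls\delta$. So $\|\nabla v(t)\|\ls\delta$ for $t\ge1$, by Proposition \ref{osc} and \eqref{grad}.

Suppose that the maximum $Q$ of $\|\ddb v\|$ over $[0,t]$ is attained at $t\ge1$. We have
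\[
(\partial_t-\Delta)\Delta v=\langle\Ric,\ddb v\rangle .
\]
By Lemma \ref{ric} and \eqref{grad}, $\|\nabla\Delta v(t)\|\ls Q$. Then \eqref{scaled} gives $Q\ls k^{1/2}\delta+k^{-1/2}Q$. Fixing $k$ large, we get $Q\ls\delta$. Thus
\[
-C\delta\,\omega_t^s\le\partial_s\omega_t^s\le C\delta\,\omega_t^s
\]
for all $s$ and $t$. It remains to integrate over $s\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We may assume $t\ge1$. Put $r=r(x,t)$. By the curvature bound and noncollapsing, there are holomorphic coordinates on $B_{\omega_t}(x,cr)$ in which $\omega_t$ is uniformly equivalent to the Euclidean metric. By Theorem \ref{th1} and Lemma \ref{ric}, so is $\omega'_{t'}$ for $t-r^2\le t'\le t$. The interior estimates of [ShW] then give $|\Rm(\omega'_t)|\ls r^{-2}$ on a smaller ball of comparable radius. Hence $r'\gtrsim r$. The reverse inequality follows by symmetry.

By Lemma \ref{ric}, both sequences in the theorem are noncollapsed and have bounded Ricci curvature. They are polarized up to bounded scale factors. So they subconverge to normal complex spaces, whose holomorphic functions are exactly the local limits of holomorphic functions ([DS2, Section 2.1], [LS1]). By Theorem \ref{th1}, the identity maps subconverge to a bi-Lipschitz homeomorphism. Since both sequences have the same holomorphic functions, this homeomorphism identifies the two structure sheaves.
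\end{proof}

\end{document}
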